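\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{\alph{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\ar}{\mathrm{ar}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\begin{document}
\title{On Suslin homology, symbols and tame reciprocity over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
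We show that for a function field of any dimension over a finite field,
Milnor $K$-theory maps rationally onto weight homology. It follows that the
conjecture which governs the finite generation of Suslin homology only has to
be checked in the middle degree. We then prove Geisser's tame reciprocity
conjecture for all separated schemes of finite type over a finite field.
Resolution of singularities is not assumed.
\end{abstract}

\section{Introduction}
The Suslin homology $H_i^S(X,\Z)$ of a scheme $X$ over a field is the homology
of the complex of finite correspondences $C_*(X)=\Cor(\Delta^*,X)$ \cite{SV}.
Let the base field be $\F_q$, with algebraic closure $k$ and Weil group
$G=\langle\varphi\rangle$. Geisser \cite{G1} defined two further theories:
arithmetic homology $H_i^\ar(X,\Z)$ is the homology of the cone of $1-\varphi$
on $C_*(\bar X)$, and Kato-Suslin homology $H_i^{KS}(X,\Z)$ is the homology of
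$C_*(\bar X)_G$. Assuming resolution of singularities, he proved that the finite
generation of all $H_i^S(X,\Z)$, the finite generation of all $H_i^\ar(X,\Z)$,
and the vanishing of $H_i^{KS}(X,\Z)$ for smooth $X$ and $i>0$ are each
equivalent to the following case of Parshin's conjecture.

\medskip
\noindent{\bf Conjecture $P_0$:} {\it If $X$ is smooth and projective over
$\F_q$, then $CH_0(X,i)$ is torsion for all $i>0$.}
\medskip

The torsion side of this picture is given by Kato's conjecture, see
Jannsen-Saito \cite{JS} and Kerz-Saito \cite{KS}, and Kelly-Saito \cite{KeS}
treated Kato-Suslin homology without resolution after inverting $p$. These
results do not control uniquely divisible subgroups, which are the subject of
$P_0$. The conjecture is known for curves \cite{Har}, and for varieties with
finite dimensional motive by the argument of Soul\'e \cite{So,Ka}.
(A recent preprint \cite{Sun} announces the conjectures of Tate and Beilinson,
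which would imply $P_0$. We make no use of it.)

By devissage, $P_0$ says that for every function field $K$ the map from
rational higher Chow groups of zero-cycles to weight homology is bijective,
see \cite{G3}. Our main result is that this map is always surjective. Weight
homology of $K$ lives in one degree, and the statement takes the following form.

\begin{theorem}\label{A}
Let $K$ be finitely generated of transcendence degree $d$ over $\F_q$, and let
$U$ run through the smooth models of $K$. Then the symbol map
$$K_d^M(K)\otimes\Q_l\longrightarrow \colim_U H^d(\bar U,\Q_l(d))^G$$
is surjective.
\end{theorem}

For $d=1$ this expresses that the class group is torsion. In general it is the
Beilinson-Tate conjecture \cite{J1} for $H^d(-,\Q_l(d))$ at the generic point of
a $d$-dimensional variety. It allows us to replace $P_0$, in all of Geisser's
equivalences, by a condition on a single group for each variety.

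\begin{theorem}\label{B}
Suppose that $CH_0(Y,\dim Y)$ is torsion for all smooth, projective, connected
$Y$ with $1\le\dim Y\le n$. Then $CH_0(X,i)$ is torsion for $1\le i\le n$ and
smooth projective $X$ of any dimension. In particular, $P_0$ is equivalent to
its special case $i=\dim X$.
\end{theorem}

The hypothesis is clear for $n=1$, and we apply this to class field theory.
Geisser conjectured that for every $X$ the group $H_1^\ar(X,\Z)$ embeds as a
dense subgroup into $\pi_1^t(X)^{ab}$ \cite[Conj.\ 9.1]{G1}. Geisser and Schmidt
\cite{GS2} constructed a surjection $\rec$ from $H_1^\ar(X,\Z)$ to a finitely
generated group $\Pi(X)$, the Weil subgroup of the abelianized enlarged tame
fundamental group. Under resolution of singularities they showed that its kernel
is the maximal divisible subgroup. The conjecture was thus known if one assumes
both resolution and $P_0$. We remove both assumptions.

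\begin{theorem}\label{C}
a) If $X$ is smooth over $\F_q$, then $H_1^{KS}(X,\Z)=0$.

b) For every $X$ over $\F_q$, the map $\rec:H_1^\ar(X,\Z)\to\Pi(X)$ is an
isomorphism of finitely generated groups. In particular,
$H_1^\ar(X,\Z)\to\pi_1^t(X)^{ab}$ is injective with dense image.
\end{theorem}

We do not prove $P_0$ itself. By Theorem \ref{B}, the next case to be settled is
$CH_0(Y,2)$ for surfaces $Y$.

To prove Theorem \ref{A} we view a linear form on the cokernel as a real
function on configurations of hypersurface sections. Over a large finite field
we show that, after normalization, its $L^2$-norm is at most a small multiple of
itself. This is modeled on Garland's vanishing theorem \cite{Ga}. The spectral
estimates come from the Lang-Weil theorem applied to fiber products, an idea
which appears in Tao's algebraic regularity lemma \cite{Tao}.

Notation: Schemes are separated and of finite type over $\F_q$ or $k$, the
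characteristic is $p$, and $l\ne p$ is a prime. We write
$\bar X=X\times_{\F_q}k$. An snc divisor is a reduced divisor with strict normal
crossings. If $\sigma$ is a tuple, then $\sigma^j$ is obtained by omitting the
entry with index $j$.

\section{Weight homology}
In Sections 2 to 5 we work over $k$. By \cite{De}, the group $H^i_c(X,\Q_l)$ is
the direct sum of its parts of pure weight under a power of Frobenius. Let
$H_i^W(X)$ be the dual of the part of weight zero; this is the $l$-adic form of
Jannsen's weight homology \cite{J2}. Since $CH_0(X,i,\Z/l^r)$ is dual to
$H^i_c(X,\Z/l^r)$ \cite{G4}, there is a cycle map
$$\rho_i:CH_0(X,i)\otimes\Q_l\to H_i^W(X).$$
We use the following standard properties \cite{G4,GL2}.

\begin{enumerate}
\item Both sides have proper push-forwards and localization sequences, and
$\rho$ is compatible with them.
\item If $X$ is smooth of pure dimension $d$, then $H_i^W(X)$ is the weight zero
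part of $H^{2d-i}(X,\Q_l(d))$. It vanishes for $i>0$ if $X$ is proper, and for
$i<d$ if $X$ is affine. The map $\rho$ is compatible with pull-back between
smooth schemes of dimension $d$, and sends a symbol of units
$\{f_1,\dots,f_d\}$ to the product of their Kummer classes.
\item For a function field $K$ of transcendence degree $d$ over $k$ we define
both sides as colimits over the models of $K$. Then $CH_0(K,i)=0$ for $i<d$, and
$CH_0(K,d)=K_d^M(K)$ \cite{To}. If $K'/K$ is finite, then pull-back followed by
push-forward is multiplication by $[K':K]$ on both sides.
\end{enumerate}

Let $X$ be smooth, projective and connected of dimension $d$, let $D$ be an snc
divisor, and $U=X-D$. For $x\in X(k)$, the cohomology of the preimage of $U$ in
the henselization at $x$ is the exterior algebra on the Kummer classes of local
equations of the components of $D$ through $x$. Hence a class $w\in H_d^W(U)$
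restricts to zero there unless $x$ lies on $d$ components $D_1,\dots,D_d$. In
that case we call $x$ a \emph{corner} of $D$, and $w$ restricts to a multiple
$w(x;D_1,\dots,D_d)\in\Q_l$ of the product of the Kummer classes.

\begin{lemma}\label{snc}
a) The class $w$ is determined by its coefficients at the corners. If $C$ is a
component of $D_2\cap\dots\cap D_d$, then
$\sum_x w(x;D_x,D_2,\dots,D_d)=0$, where $x$ runs through the corners on $C$ and
$D_x$ is the remaining component of $D$ through $x$.

b) If $K$ has transcendence degree $d$, then $H_i^W(K)=0$ for $i\ne d$.
\end{lemma}

\begin{proof}
Let $D^{(b)}$ be the disjoint union of the $b$-fold intersections of components.
In the Leray spectral sequence
$$E_2^{a,b}=H^a(D^{(b)},\Q_l(d-b))\Rightarrow H^{a+b}(U,\Q_l(d)),$$
the term $E_2^{a,b}$ is pure of weight $a+2b-2d$. For $a+b=d$ this weight is
$-a$. So $H_d^W(U)$ embeds into the kernel of $E_2^{0,d}\to E_2^{2,d-1}$, which
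is the alternating sum of the Gysin maps. This gives a). For $a+b<d$ the weights
are negative, so $H_i^W(U)=0$ for $i>d$. The same then holds for $K$ by de
Jong's theorem \cite{dJ} and property c). For $i<d$ use affine models.
\end{proof}

\section{Split hypersurface sections}\label{split}
Let $X$ be smooth, projective and connected of dimension $d\ge2$, and let
$\nu\ge3$. We fix a very ample line bundle $L$ such that every finite subscheme
of length at most $\nu+d+1$ imposes independent conditions on $|L|\cong\PP^N$.
All large powers of an ample bundle have this property. We will often use the
following form of Bertini's theorem.

\medskip
\noindent(B) {\it Let $D$ be an snc divisor and $S$ a set of at most $\nu$
points, none of which is a corner of $D$. Then a general $B\in|L|$ through $S$ is
smooth, and $D+B$ is snc.}
\medskip

Indeed, let $W$ be $X$ or an intersection of components of $D$, of dimension $j$.
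For $B\supset S$, failure of transversality to $W$ at a point $y$ imposes $j+1$
conditions if $y\notin S$, and $j\ge1$ conditions if $y\in S$.

\subsection{Two lemmas}
The first lemma is the classical uniform position argument \cite{Ha}, arranged
so that it works in every characteristic.

\begin{lemma}\label{mono}
Let $C_1,\dots,C_s\subset X$ be distinct smooth connected closed curves and $S$ a
set of two points. Consider the variety parametrizing the $B\in|L|$ through $S$
which meet each $C_j$ transversally, together with an ordering of each of the
sets $(B\cap C_j)-S$. It is irreducible of dimension $N-2$.
\end{lemma}

\begin{proof}
Let $\Lambda\cong\PP^{N-2}$ consist of the members through $S$. The variety is a
torsor under a product of symmetric groups $\prod_j\Sigma_j$ over a dense open
subset of $\Lambda$, and we have to show that the monodromy group $\Gamma$ is
the full product. The triples $(B,y,y')$ with $B\in\Lambda$ and distinct
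$y,y'\in (B\cap C_j)-S$ form a projective bundle over an irreducible surface.
Hence $\Gamma$ acts doubly transitively on the $j$th set.

Choose $y\in C_j$ outside of $S$ and the other curves. Let $B_0\in\Lambda$ be
general among the members tangent to $C_j$ at $y$. Since subschemes of length $6$
impose independent conditions, $B_0$ meets $C_j$ with multiplicity two at $y$,
and all other intersections with the $C_i$ are transversal. Over the
henselization of $\Lambda$ at $B_0$, the finite flat schemes
$\{(B,z): z\in B\cap C_i\}$ therefore split into sections and a single double
cover, which passes through $(B_0,y)$. This double cover is generically etale. It
is integral, because the incidence variety is a projective bundle over $C_j-S$.
So $\Gamma$ contains a transposition of $\Sigma_j$ which is trivial in the other
factors. By double transitivity it contains all of them.
\end{proof}

On a finite probability space we write $\E_U$ for the conditional expectation
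with respect to a random variable $U$. It is the orthogonal projection onto the
functions of $U$.

\begin{lemma}\label{mix}
Let $U,V,W$ be random variables such that $W$ is both a function of $U$ and a
function of $V$. For values $u,u'$ of $U$ put
$$K(u,u')=\sum_v\Pr(v\mid u)\Pr(u'\mid v),\qquad P(u,u')=\Pr(u'\mid W=W(u)).$$
Suppose that for every $u$ we have $K(u,u')\ge(1-\eta)P(u,u')$ for all $u'$
outside of a set of $P(u,-)$-measure at most $\eta$. Then the operators
$\E_V\E_U-\E_W$ and $\E_U\E_V-\E_W$ have norm at most $2\sqrt\eta$.
\end{lemma}

\begin{proof}
Let $T=\E_V\E_U-\E_W$; the other operator is its adjoint. The operator
$T^*T=\E_U\E_V\E_U-\E_W$ vanishes on the orthogonal complement of the functions
of $U$, and has the matrix $K-P$ on the functions of $U$. The rows of $K$ and $P$
are probability measures, so
$\sum_{u'}|K-P|=2\sum_{u'}\max(P-K,0)\le4\eta$. This bounds the eigenvalues of
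$T^*T$.
\end{proof}

\subsection{The estimate}
Let $Z_1,\dots,Z_t\in|L|$, where $0\le t<d$, be such that $Z=\sum Z_j$ is snc.
The $Z_j$ may be reducible. Put $e=d-t$ and $Y=\bigcap Z_j$, so that $Y=X$ if
$t=0$. The irreducible components $Y_a$ of $Y$ are smooth of dimension $e$. Let
$Y^\circ\subset Y$ be the set of points lying on exactly $t$ components of $Z$.
It is the disjoint union of the $Y_a^\circ=Y_a\cap Y^\circ$.

We call a tuple $\alpha=(A_1,\dots,A_j)$ of $j\le e$ smooth members of $|L|$
\emph{transversal} if $Z+\sum A_i$ is snc, and write $Y\cap\alpha$ for
$Y\cap A_1\cap\dots\cap A_j$. If $j<e$, then $Y_a\cap\alpha$ is smooth and
connected, $Y_a^\circ\cap\alpha$ is dense in it, and no point of
$Y^\circ\cap\alpha$ is a corner of $Z+\sum A_i$. If $j=e$, then $Y\cap\alpha$
consists of $m=L^d$ points of $Y^\circ$, of which $m_a=L^e\cdot Y_a$ lie on
$Y_a$.

We descend $X$, $L$, the $Z_j$ and the $Y_a$ to a finite field, and let $\kappa$
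be a finite extension of it with $Q$ elements. In this subsection, rational means
$\kappa$-rational. A rational transversal $e$-tuple $\alpha$ is \emph{split} if
all points of $Y\cap\alpha$ are rational. Let $\mathcal C^j$ be the space of real
functions $g(x;\alpha)$, alternating in $\alpha$, of a rational transversal
$j$-tuple $\alpha$ and a rational point $x\in Y^\circ\cap\alpha$. Define
$\nabla:\mathcal C^{j-1}\to\mathcal C^j$ by
$$\nabla g(x;\alpha)=\sum_{i=1}^j(-1)^{i-1}g(x;\alpha^i).$$
Then $\nabla\nabla=0$.

\begin{proposition}\label{key}
Let $Q$ be sufficiently large in terms of $X$, $L$ and the $Z_j$. Suppose that
$g\in\mathcal C^{e-1}$ satisfies
\begin{equation}\label{hyp}
\sum_{x\in Y\cap\alpha}\nabla g(x;\alpha)=0\qquad\text{for all split }\alpha.
\end{equation}
Then $\nabla g=\nabla c$ for some $c\in\mathcal C^{e-1}$ such that $c(x;\gamma)$
depends only on $\gamma$ and on the component of $Y$ containing $x$.
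\end{proposition}

\begin{proof}
Fix a function $a(i)$ on $\{1,\dots,m\}$ which takes each value $a$ exactly $m_a$
times. Let $\Omega$ be the set of $(A_1,\dots,A_e,x_1,\dots,x_m)$ such that
$\alpha=(A_1,\dots,A_e)$ is split and the $x_i\in Y_{a(i)}$ enumerate
$Y\cap\alpha$. We give $\Omega$ the uniform measure. It is invariant under
permutations of the $A_j$, and under the permutations of the $x_i$ which preserve
$a(i)$. We write $\gamma=(A_1,\dots,A_{e-1})$ and $B=A_e$. If $e\ge2$ we also
write $\gamma=(\beta,A)$.

\emph{Step 1: Counting.} The Lang-Weil estimate \cite{LW} is uniform over the
geometrically irreducible fibers of a morphism of finite type. So we have the
following, where $\sim$ means that the quotient tends to $1$ for $Q\to\infty$,
uniformly in all choices.
\begin{itemize}
\item[(1)] If $\alpha'$ is a rational transversal $j$-tuple with $j<e$, then
$Y_a^\circ\cap\alpha'$ has $\sim Q^{e-j}$ rational points. By (B), through
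$r\le3$ distinct rational points of $Y^\circ\cap\alpha'$ there pass
$\sim Q^{N-r}$ rational $A'$ for which $(\alpha',A')$ is transversal.
\item[(2)] Fix indices $i\ne i'$, a rational transversal $(e-1)$-tuple $\gamma$,
and distinct rational points $x\in Y^\circ_{a(i)}\cap\gamma$ and
$y\in Y^\circ_{a(i')}\cap\gamma$. Let $n(\gamma,B)$ be the number of elements of
$\Omega$ with $\alpha=(\gamma,B)$, $x_i=x$ and $x_{i'}=y$. Then
$\sum_Bn(\gamma,B)\sim Q^{N-2}$.
\item[(3)] If $\gamma'$ is a second such tuple through $x,y$, and the curves
$Y\cap\gamma$ and $Y\cap\gamma'$ have no common component, then
$\sum_Bn(\gamma,B)n(\gamma',B)\sim Q^{N-2}$.
\end{itemize}
In (2) and (3) we are counting the rational points of an open subset, non-empty
by (B), of the variety of Lemma \ref{mono}.

\emph{Step 2: Independence.} Fix $i\ne i'$ and put $x=x_i$, $y=x_{i'}$. We claim
that Lemma \ref{mix} applies to the following triples, with $\eta\to0$ for
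$Q\to\infty$. The last two are only considered for $e\ge2$.
$$\begin{array}{llll}
\text{(I)}&U=(\gamma,x),&V=(\gamma,y),&W=\gamma;\\
\text{(II)}&U=(\beta,A,x,y),&V=(\beta,B,x,y),&W=(\beta,x,y);\\
\text{(III)}&U=(\beta,x,y),&V=(\beta,A,x),&W=(\beta,x).
\end{array}$$
By (2), all values of $(\gamma,x,y)$ allowed there occur with asymptotically
equal probability, so their conditional probabilities can be read off from (1).

In (I), let $u=(\gamma,x)$ and $u'=(\gamma,x')$. There are $\sim Q$ intermediate
points $y$, so $K(u,u')\sim Q\cdot Q^{-1}Q^{-1}\sim P(u,u')$.

In (II), let $u'$ arise from $u$ by replacing $A$ by $A'$. By (2), (3) and the
symmetry in $A$ and $B$ we get
$K(u,u')\sim Q^{N-2}\cdot Q^{2-N}Q^{2-N}\sim P(u,u')$, unless $A'$ contains a
component of $Y\cap\gamma$. This excludes $O(Q^{N-3})$ of the $\sim Q^{N-2}$
values of $A'$.

In (III), let $u'=(\beta,x,y')$ with $y'\ne y$. There are $\sim Q^{N-3}$ choices
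of $A$ through $x,y,y'$, so
$K(u,u')\sim Q^{N-3}\cdot Q^{2-N}Q^{-1}=Q^{-2}\sim P(u,u')$.

This proves the claim. Let $\epsilon$ be a common bound for the resulting operator
norms. It is independent of $g$ and tends to $0$.

\emph{Step 3: Normalization.} Put $u_i=g(x_i;\gamma)\in L^2(\Omega)$ and
$\|g\|^2=\sum_i\|u_i\|^2$. By (1) and (2) this is a Euclidean norm on
$\mathcal C^{e-1}$ for large $Q$. Consider the subspace spanned by
$\nabla\mathcal C^{e-2}$ (if $e\ge2$) and by the functions with
$c(x;\gamma)=c_a(\gamma)$ for $x\in Y_a$ and $\sum_am_ac_a=0$. Its elements
satisfy both \eqref{hyp} and the conclusion. We can therefore assume that $g$ is
orthogonal to it, and will show that $g=0$.

The function $b_a=\E_\gamma u_i$ depends only on $a=a(i)$ and is alternating. Put
$b=\frac1m\sum m_ab_a$ and $c_a=b_a-b$. Then
$0=\langle g,c\rangle=\sum m_a\|c_a\|^2$, so
\begin{equation}\label{n1}
\E_\gamma u_i=b\qquad\text{for all }i.
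\end{equation}
If $e\ge2$, define $f\in\mathcal C^{e-2}$ by $f(x_i;\beta)=\E_{(\beta,x_i)}u_i$.
By the symmetry in the $A_j$ we have
$0=\langle g,\nabla f\rangle=\pm(e-1)\sum_i\|f(x_i;\beta)\|^2$, so
\begin{equation}\label{n2}
\E_{(\beta,x_i)}u_i=0\qquad\text{for all }i.
\end{equation}

\emph{Step 4: Conclusion.} Put $G_j=\sum_ig(x_i;\alpha^j)$, so that
$G_e=\sum u_i$. By (I) and \eqref{n1}, we have
$\langle u_i,u_{i'}\rangle\ge\|b\|^2-\epsilon\|g\|^2$ for $i\ne i'$. Hence
$$\|G_e\|^2\ge(1-m^2\epsilon)\|g\|^2.$$
If $e\ge2$, then (II), (III) and \eqref{n2} give, for any $i'\ne i$,
$$\|\E_{(\beta,B,x_i,x_{i'})}u_i\|\le\|\E_{(\beta,x_i,x_{i'})}u_i\|+\epsilon\|g\|
\le2\epsilon\|g\|.$$
Each summand of $G_{e-1}$ has norm at most $\|g\|$, and is a function of
$(\beta,B,x_i,x_{i'})$ for a suitable $i'\ne i$. Therefore
$|\langle G_e,G_{e-1}\rangle|\le2m^2\epsilon\|g\|^2$. By symmetry the same bound
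holds for $\langle G_e,G_j\rangle$ for all $j<e$. Now \eqref{hyp} says that
$\sum_j(-1)^jG_j=0$, and pairing this with $G_e$ gives
$$(1-m^2\epsilon)\|g\|^2\le2(e-1)m^2\epsilon\|g\|^2.$$
Thus $g=0$ as soon as $2em^2\epsilon<1$.
\end{proof}

\section{Symbols}
\begin{theorem}\label{surj}
For every function field $K$ over $k$ and every $i$, the map
$\rho_i:CH_0(K,i)\otimes\Q_l\to H_i^W(K)$ is surjective.
\end{theorem}

This implies Theorem \ref{A}: an invariant class has weight zero, so it comes from
$K_d^M(K\otimes\F_{q^r})\otimes\Q_l$ for some $r$, and we take the norm divided
by $r$. The proof of Theorem \ref{surj} uses the following combinatorial
statement.

\subsection{Frames}
Let $X$ be as in Section \ref{split} and $D=\sum D_j$ an snc divisor. Take
$\nu\ge3$ at least as large as the number of corners of $D$. Choose $L$ as in
Section \ref{split} with all $L(-D_j)$ very ample. By Bertini's theorem there are
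members $Z_j=D_j+M_j$ of $|L|$ such that $\sum Z_j$ is snc. We call the $Z_j$
\emph{special vertices} and the smooth members of $|L|$ \emph{ordinary vertices}.

A \emph{frame} is a tuple $\sigma$ of at most $d$ vertices whose sum is snc. We
write $X_\sigma$ for the intersection of the entries of a tuple. Let $F$ be the
$\Q$-vector space generated by symbols $[x;\sigma]$, alternating in $\sigma$,
where $\sigma$ is a frame of length $d$ and $x\in X_\sigma$. Let $F'$ be generated
in the same way by the $[C;\tau]$, where $\tau$ is a frame of length $d-1$ and
$C$ is an irreducible component of the curve $X_\tau$. A point $x\in X_\sigma$
lies on exactly one component of each entry of $\sigma$, hence on exactly one
component $C_j$ of $X_{\sigma^j}$. We define $\delta:F\to F'$ and
$\langle\sigma\rangle\in F$ by
$$\delta[x;\sigma]=\sum_{j=1}^d(-1)^{j-1}[C_j;\sigma^j],\qquad
\langle\sigma\rangle=\sum_{x\in X_\sigma}[x;\sigma].$$
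Then
\begin{equation}\label{deltasum}
\delta\langle\sigma\rangle=\sum_{j=1}^d(-1)^{j-1}\sum_{C\subset X_{\sigma^j}}
(L\cdot C)\,[C;\sigma^j].
\end{equation}
Call a tuple of vertices $\pi=(V_0,\dots,V_d)$ \emph{admissible} if all $\pi^j$
are frames. For admissible $\pi$ we put
$$s(\pi)=\sum_{j=0}^d(-1)^j\langle\pi^j\rangle,\qquad
r(x;\pi)=\sum_{j=0}^d(-1)^j[x;\pi^j]\quad\text{if }x\in X_\pi.$$
These elements are killed by $\delta$, because the terms cancel in pairs. Let
$R\subset\ker\delta$ be their span.

\begin{proposition}\label{frames}
Let $z\in\ker\delta$ be a combination of generators each of which contains an
ordinary vertex. Then $z\in R$.
\end{proposition}

\begin{proof}
Let $t<d$ be the largest number of special vertices in a generator occurring in
$z$, and let $e=d-t$. It suffices to show that $z$ is congruent modulo $R$ to a
combination of generators with fewer than $t$ special vertices. Fix a tuple $T$
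of $t$ distinct special vertices. We use the notation of Proposition \ref{key}
for $T$, so that $Y=X_T$.

Let $F_T\subset F$ be spanned by the $[x;\alpha,T]$ with $\alpha$ a transversal
$e$-tuple, and let $z_T$ be the component of $z$ in $F_T$. Let $\delta_T$ be the
part of $\delta|_{F_T}$ in which an ordinary vertex is omitted. Since $t$ is
maximal, $\delta_Tz_T=0$. If $\pi=(V_0,\dots,V_e,T)$ is admissible with ordinary
$V_j$, let $r_T(x;\pi)$ be the component of $r(x;\pi)$ in $F_T$. It is killed by
$\delta_T$, and the other terms of $r(x;\pi)$ have $t-1$ special vertices.

We claim that $z_T$ lies in the span of the $\langle\alpha,T\rangle$ and the
$r_T(x;\pi)$. Let $h:F_T\to\Q$ be a linear form vanishing on them. Choose $\kappa$
so large that Proposition \ref{key} applies and all generators occurring in $z_T$
are rational. For each rational $x\in Y^\circ$ let $B_x\in|L|$ be a general member
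through $x$, defined over $k$. By (B), the tuple $(B_x,\gamma,T)$ is a frame and
$(B_x,\alpha,T)$ is admissible, for all of the finitely many rational transversal
tuples $\gamma,\alpha$ of lengths $e-1,e$ through $x$. Define
$g\in\mathcal C^{e-1}$ by $g(x;\gamma)=h[x;B_x,\gamma,T]$. Since $h$ kills
$r_T(x;B_x,\alpha,T)$, we have
$$h[x;\alpha,T]=\nabla g(x;\alpha)$$
for all rational generators. Since $h$ kills $\langle\alpha,T\rangle$, the function
$g$ satisfies \eqref{hyp}. So $\nabla g=\nabla c$, where $c(x;\gamma)$ depends
only on $\gamma$ and the component of $Y\cap\gamma$ through $x$. This means that
$h$ factors through $\delta_T$ on the span of the rational generators. Hence
$h(z_T)=0$, and the claim follows.

After subtracting elements $r(x;\pi)$ from $z$ we can thus assume that
$z_T=\sum\omega_\alpha\langle\alpha,T\rangle$. By \eqref{deltasum} and
$\delta_Tz_T=0$, the alternating chain $\sum\omega_\alpha\alpha$ is a cycle:
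$\sum_\alpha\sum_j(-1)^j\omega_\alpha\alpha^j=0$. For general $B\in|L|$, all the
tuples $(B,\alpha,T)$ with $\omega_\alpha\ne0$ are admissible. In
$\sum\omega_\alpha s(B,\alpha,T)$, the terms omitting $B$ add up to $z_T$, the
terms omitting an entry of $\alpha$ cancel, and the others have $t-1$ special
vertices. Doing this for each $T$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{surj}}
By Lemma \ref{snc} we can assume that $i=d$ is the transcendence degree of $K$.
By de Jong's theorem and push-forward, it suffices to treat a class
$w\in H_d^W(X-D)$, where $X$ is a smooth projective model of $K$ and $D$ is snc.
The case $d=0$ is clear. For $d=1$ the class $w$ is given by a divisor of degree
zero, and the Jacobian of $X$ is a torsion group. Let $d\ge2$.

For a corner $x$ of $D$ on $D_{j_1},\dots,D_{j_d}$, put
$\sigma_x=(Z_{j_1},\dots,Z_{j_d})$ and $w_x=w(x;D_{j_1},\dots,D_{j_d})$. By Lemma
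\ref{snc}, the element
$$z=\sum_xw_x[x;\sigma_x]\in F\otimes\Q_l$$
is killed by $\delta$. The corners of $D$ lie on no $M_j$, so they are not corners
of any sum of $d-1$ special vertices. By (B) there is an ordinary vertex $B$
through all corners of $D$ such that all $(B,\sigma_x)$ are admissible.
Proposition \ref{frames}, tensored with $\Q_l$, applies to
$z-\sum w_x\,r(x;B,\sigma_x)$. So we can write
\begin{equation}\label{decomp}
z=\sum_\pi\lambda_\pi s(\pi)+\sum_{x,\pi}\mu_{x,\pi}\,r(x;\pi).
\end{equation}
For $\pi=(V_0,\dots,V_d)$ choose functions $f_j$ with divisor $V_j-V_0$, and let
$\xi_\pi=\{f_1,\dots,f_d\}$. We show that $w=\sum\lambda_\pi\rho(\xi_\pi)$ in
$H_d^W(K)$.

Choose an alteration $f:X'\to X$, with $X'$ smooth and projective, and an snc
divisor $D'$ containing the preimages of $D$ and of all vertices in
\eqref{decomp}. By property c) and Lemma \ref{snc}, it suffices to compare the
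coefficients of the pull-backs at a corner $x'\in D'_1\cap\dots\cap D'_d$ of $D'$.
For a vertex $V$ let $v(V)\in\Z^d$ be the vector of multiplicities of $f^*V$
along $D_1',\dots,D_d'$. It is zero if $f(x')\notin V$. Define a linear form
$\psi$ on $F$ by
$$\psi[x;V_1,\dots,V_d]=\begin{cases}\det(v(V_1),\dots,v(V_d))&x=f(x'),\\
0&x\ne f(x').\end{cases}$$
Near $x'$, a local equation of a vertex $V$ occurring in \eqref{decomp} pulls back
to a unit times the monomial with exponent $v(V)$. By the local description before
Lemma \ref{snc}, the coefficient of $f^*w$ at $x'$ is therefore $\psi(z)$, and the
coefficient of $f^*\rho(\xi_\pi)$ is
$$\det\big(v(V_1)-v(V_0),\dots,v(V_d)-v(V_0)\big)=\psi(s(\pi)).$$

It remains to see that $\psi(r(x;\pi))=0$ for $x=f(x')$. Any $d$ of the local
equations of $V_0,\dots,V_d$ generate the maximal ideal at $x$, so each of them
lies in the ideal generated by the others. Applying the lexicographic valuation
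at $x'$, we see that the lexicographic minimum of $v(V_0),\dots,v(V_d)$ is
attained twice. Hence the alternating sum of determinants vanishes.
\qed

\section{Conjecture $P_0$}
The group $CH_0(\bar X,i)_\Q$ is the union of the groups
$CH_0(X\otimes\F_{q^r},i)_\Q$, so we can continue to work over $k$.

\begin{theorem}\label{middle}
Let $n\ge1$, and assume that $CH_0(Y,\dim Y)$ is torsion for all smooth,
projective, connected $Y$ with $0<\dim Y<n$. Then for every proper $X$, the kernel
of $\rho_n$ is spanned by the images of the groups $CH_0(Y,n)$, where $Y\to X$
runs through the maps from smooth projective $Y$ of dimension at most $n$.
\end{theorem}

\begin{proof}
We use induction on $n$. First note that $\rho_{n-1}$ is injective for all proper
schemes. For $n=1$ this holds because zero-cycles of degree zero on a connected
proper scheme over $k$ are torsion. For $n>1$ it follows from the case $n-1$ and
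the hypothesis, because $CH_0(Y,n-1)$ is a direct summand of
$CH_0(Y\times\PP^{n-1-\dim Y},n-1)$.

We now argue by induction on $\dim X$. Let $\xi$ be in the kernel of $\rho_n$ and
let $\eta$ be a generic point of $X$. If $\eta$ has dimension greater than $n$, then
$\xi|_\eta=0$. Otherwise choose a smooth projective alteration $Y$ of the closure
of $\eta$, and pull $\xi|_\eta$ back to $k(Y)$. Its boundary in
$\colim_{Z\subsetneq Y}CH_0(Z,n-1)\otimes\Q_l$ is killed by $\rho_{n-1}$, hence is
zero. So the pull-back extends to $Y$, and the extension is killed by $\rho_n$
because $H_n^W(Y)=0$. Subtracting multiples of the push-forwards of these
extensions, we can assume that $\xi$ vanishes at all generic points.

Then $\xi$ comes from a class $\zeta$ on a nowhere dense closed subscheme $Z$.
After enlarging $Z$, the class $\rho_n(\zeta)$ is the boundary of an element of
$\bigoplus_\eta H_{n+1}^W(k(\eta))$. By Theorem \ref{surj} this element is
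$\rho_{n+1}(\theta)$ for some $\theta$. Enlarging $Z$ again, we get a class
$\zeta-\partial\theta$ on $Z$ which maps to $\xi$ and is killed by $\rho_n$. We
conclude by the induction hypothesis for $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $X$ smooth and projective and $1\le i\le n$ we have $H_i^W(X)=0$. So
$CH_0(X,i)\otimes\Q_l$ is spanned by the images of groups $CH_0(Y,i)$ with
$\dim Y\le i$. These are summands of the torsion groups
$CH_0(Y\times\PP^{i-\dim Y},i)$.
\end{proof}

A smooth projective connected curve $Y$ has $CH_0(Y,1)=k^\times$, which is torsion.
Hence we obtain unconditionally:

\begin{corollary}\label{low}
Let $X$ be smooth and projective. Then $CH_0(X,1)_\Q=0$, and $CH_0(X,2)_\Q$ is
spanned by the images of $CH_0(Y,2)$ for smooth projective surfaces $Y\to X$.
\end{corollary}

There is a similar statement for the homology $\tilde H_i(X)$ of the Gersten
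complex with $\bigoplus_{x\in X_{(i)}}K_i^M(k(x))_\Q$ in degree $i$. The vanishing
of these groups for $i>0$ and smooth projective $X$ is the rational part of
Geisser's integral Kato conjecture \cite{G2}. He reduced it to the two degrees
$i=\dim X$ and $i=\dim X-1$, see \cite[\S4]{G2} and \cite{G3}. The second degree is
not needed:

\begin{proposition}
Suppose that $\tilde H_{\dim Y}(Y)=0$ for all smooth, projective, connected $Y$
with $1\le\dim Y\le n$. Then $\tilde H_i(X)\otimes\Q_l\cong H_i^W(X)$ for all $X$
and all $i\le n$.
\end{proposition}

\begin{proof}
By Lemma \ref{snc}b) and the niveau spectral sequence, $H_*^W(X)$ is the homology
of the complex with terms $\bigoplus_{x\in X_{(i)}}H_i^W(k(x))$. By Theorem
\ref{surj} the Gersten complex, tensored with $\Q_l$, maps onto it. So it suffices
to show that $\rho_d$ is injective for fields of transcendence degree $d\le n$.
This is clear for $d=0$. For $d>0$ we can assume that the field has a smooth
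projective model $Y$. By induction on $d$ an element of the kernel has no residues,
so it lies in $\tilde H_d(Y)\otimes\Q_l=0$.
\end{proof}

\section{Kato-Suslin homology}
From now on schemes are over $\F_q$. We use the following results, none of which
depends on resolution of singularities.

\begin{enumerate}
\item There is a natural surjection $\rec:H_1^\ar(X,\Z)\to\Pi(X)$. The group
$\Pi(X)$ is finitely generated with profinite completion $\pi_1^t(X)^{ab}$
\cite[Thms.\ 1.1, 1.2]{GS2}. Here a covering is tame if its pull-back to every
smooth curve is tame.
\item If $X$ is smooth, then the composition
$H_0^S(X,\Z)\to H_1^\ar(X,\Z)\to\Pi(X)$, which sends a closed point to its
Frobenius, is an isomorphism \cite{SS,Sch}; see \cite[\S1]{GS2}.
\item We have $H_0^{KS}(X,\Z)=H_0^\ar(X,\Z)=\Z^{\pi_0(X)}$ \cite[\S3]{GS2}. If
$p\nmid m$, then $H_1^\ar(X,\Z/m)$ is dual to $H^1_\et(X,\Z/m)$ \cite[\S4]{GS2},
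so that $\rec$ is an isomorphism modulo $m$.
\end{enumerate}

By \cite[\S8]{G1}, $H_1^{KS}(X,\Z)$ is the cokernel of
$H_0^S(X,\Z)\to H_1^\ar(X,\Z)$. For smooth $X$ it is therefore isomorphic to the
direct summand $\ker(\rec)$, and it is $m$-divisible for all $m$ prime to $p$.

\subsection{Surfaces}
\begin{proposition}\label{surf}
If $U$ is a smooth affine surface or curve, then $H_1^{KS}(U,\Z)=0$.
\end{proposition}

\begin{proof}
A curve $C$ is a retract of $C\times\A^1$, so let $U$ be a surface, and let $X$ be a
smooth projective compactification. Poincar\'e duality for the motive of $X$
\cite{Dg} identifies $H_0^S(X,\Z)\to H_1^\ar(X,\Z)$ with the map
$CH_0(X)\to H_1^c(X_\ar,\Z)$ of \cite{G2}. Its cokernel is $CH_0(X,1)_\Q$ by
\cite[Cor.\ 5.6, Thm.\ 5.7a)]{G2}; the Beilinson-Lichtenbaum conjecture assumed
there is a theorem of Rost and Voevodsky. By Corollary \ref{low}, $\rec$ is
injective for $X$. Hence $\ker(\rec)$ for $U$ lies in the kernel of
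$H_1^\ar(U,\Z)\to H_1^\ar(X,\Z)$. It suffices to show that the latter kernel is
finite of order prime to $p$.

By the Gysin triangles \cite{V}, the cone of $M(U)\to M(X)$ is a successive
extension of shifts of motives $M(Z)(c)$, where $c\in\{1,2\}$ and $Z$ is smooth and
projective of dimension $2-c$. The homology groups of the sections of $M(Z)(c)$
over $k$ are the groups $H^j(\bar Z,\Z(2))$. They are torsion by the theorems of
Quillen and Harder \cite{Har}, and uniquely $p$-divisible by \cite{GL1}. So they
are isomorphic to $\bigoplus_{l\ne p}H^{j-1}_\et(\bar Z,\Q_l/\Z_l(2))$. By Weil's
theorem for curves, $1-\varphi$ is surjective with finite kernel on these groups.
Thus the arithmetic homology groups of the cone are finite of order prime to $p$.
\end{proof}

\subsection{Paths}
For any $X$ put $\mathcal P(X)=(C_1(\bar X)/\partial C_2(\bar X))_G$. The group
$C_0(\bar X)_G$ is free on the closed points of $X$, and a map $f$ acts on it by
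$x\mapsto f(x)$. The kernel and cokernel of $\partial:\mathcal P(X)\to C_0(\bar X)_G$
are $H_1^{KS}(X,\Z)$ and $H_0^{KS}(X,\Z)$. If $x,y$ are closed points of a smooth,
affine, connected curve $C$, then by Proposition \ref{surf} there is a unique
$[x,y]\in\mathcal P(C)$ with boundary $y-x$. We call the images $f_*[x,y]$ under
maps $f:C\to X$ \emph{paths}. By uniqueness, a path does not change if we replace
$C$ by a finite cover and $x,y$ by points above them.

\begin{lemma}\label{paths}
For every $X$, the group $\mathcal P(X)$ is generated by paths. If $Y\to X$ is
proper and surjective, then $\mathcal P(Y)\to\mathcal P(X)$ is surjective.
\end{lemma}

\begin{proof}
A generator $W\subset\Delta^1\times\bar X$ of $C_1(\bar X)$ is the push-forward of a
correspondence from $\Delta^1$ to the normalization of $W$. This normalization is a
component of $\bar C$ for a smooth, affine, connected curve $C$ over $X$, and
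$\mathcal P(C)$ is generated by the $[x,y]$. For the second statement, note that
every $C\to X$ lifts to $Y$ after passing to a finite cover of $C$.
\end{proof}

The next lemma is a form of the Bertini theorem of Altman and Kleiman. We include a
proof which works over a finite field.

\begin{lemma}\label{embed}
Let $C$ be a reduced, connected, affine curve whose tangent spaces have dimension
at most two. Every map from $C$ to a smooth scheme $X$ factors through a smooth
affine surface.
\end{lemma}

\begin{proof}
There is an affine torsor under a vector bundle over $X$ \cite[Prop.\ 4.4]{W}, and
$C$ lifts to it. Multiplying by an affine space, we can assume that $C$ is closed in
a smooth, affine, connected $X$ of dimension $d\ge2$, with ideal $I$. Suppose that
$d\ge3$. The differentials of the elements of $I$ span a non-zero space at every
closed point of $C$, of dimension at least two at the smooth points. They can be
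prescribed at finitely many points.

Choose $f\in I$ such that $df$ vanishes on $C$ only on a finite set $S$. Choose
$g\in I$ such that $dg\ne0$ on $S$, and such that $df,dg$ are linearly dependent on
$C$ only on a finite set $S'\supset S$. If $u=1$ on $S$ and $u=0$ on $S'-S$, then
$d(f+ug)$ has no zero on $C$. We replace $X$ by a smooth affine neighborhood of $C$
in the hypersurface $f+ug=0$ and continue.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}a)]
Consider the graph whose vertices are the closed points of $X$ and whose edges are
the data $(C,f,x,y)$ of paths with $x\ne y$. By Lemma \ref{paths}, $H_1^{KS}(X,\Z)$
is generated by the cycles of this graph, that is, by sums
$\sum_{j\in\Z/n}f_{j*}[x_j,y_j]$ with $f_j:C_j\to X$ and
$f_j(y_j)=f_{j+1}(x_{j+1})$. After replacing the $C_j$ by components of a constant
field extension, all $x_j$ and $y_j$ have isomorphic residue fields. There is then
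an isomorphism between the residue fields of $y_j$ and $x_{j+1}$ over the residue
field of their common image. Gluing the disjoint union of the $C_j$ along these
isomorphisms gives a nodal affine curve $C\to X$, and our class comes from
$H_1^{KS}(C,\Z)$. It vanishes by Lemma \ref{embed} and Proposition \ref{surf}.
\end{proof}

\section{The tame reciprocity conjecture}
It remains to pass to singular schemes. Let $H^1_t(X,\Z/m)=\Hom(\Pi(X),\Z/m)$ be
the group of tame $\Z/m$-torsors.

\begin{proposition}\label{modm}
For every $X$ and every $m\ge1$, the map $H_1^\ar(X,\Z)/m\to\Pi(X)/m$ is an
isomorphism.
\end{proposition}

\begin{proof}
Let $A=\Z/m$. Since $H_0^\ar(X,\Z)$ is free, we have
$$\Hom(H_1^\ar(X,\Z),A)=\Ext^1_G(C_*(\bar X),A).$$
As $\rec$ is surjective, it suffices to find an injective map from this group to the
finite group $H^1_t(X,A)$. The Ext-group classifies extensions of $G$-modules
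$0\to A\to E\to C_0(\bar X)\to0$ together with a $G$-map
$\tau:C_1(\bar X)/\partial C_2(\bar X)\to E$ lifting $\partial$. We call such a pair
a \emph{flat torsor}. It has a fiber $E_x$, an $A$-torsor, over each $x\in X(k)$,
and flat torsors can be pulled back.

By \cite[\S2]{GS1}, etale $A$-torsors can be pulled back along finite
correspondences, this is compatible with composition and preserves tameness, and tame
torsors on $\Delta^i_k$ are trivial. Hence a tame torsor $P$ defines a flat torsor
$\theta(P)$ with fibers $P_x$, in which $\tau$ is parallel transport along
$\Delta^1$. The functor $\theta$ commutes with pull-back.

If $X$ is smooth, then $\theta$ is an equivalence. Indeed, the automorphism groups on
both sides are $A^{\pi_0(X)}$. By Theorem \ref{C}a), flat torsors are classified by
$\Hom(H_0^S(X,\Z),A)$. Restricting to closed points shows that $\theta$ is, up to
sign, evaluation at the Frobenius elements, and this is bijective by the
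result b) quoted in Section 6.

In general choose proper surjections $Y\to X$ and $Y_1\to Y\times_XY$ with $Y$ and
$Y_1$ smooth. Let $E$ be a flat torsor on $X$, and write $E|_Y=\theta(P_Y)$. The
identity maps of the $E_x$ define an isomorphism between the two pull-backs of $P_Y$
to $Y_1$. Finite etale coverings and their morphisms satisfy descent for proper
surjections \cite[IX 3.2, 4.12]{SGA}, and equality of morphisms can be tested on
$k$-points. So this isomorphism descends to $Y\times_XY$ and satisfies the cocycle
condition. We obtain a torsor $P$ on $X$ with $P|_Y=P_Y$ and $P_x=E_x$.

The torsor $P$ is tame. To see this, let $C\to X$ be a smooth curve and write
$E|_C=\theta(P_C)$ with $P_C$ tame. The identifications $P_x=E_x=(P_C)_x$ are induced
by a morphism over a smooth finite cover of $C$ which lifts to $Y$. By descent,
$P|_C\cong P_C$.

Finally, suppose that $(E,\tau)$ and $(E',\tau')$ give isomorphic torsors. The
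isomorphism induces $G$-equivariant bijections $E_x\to E'_x$, hence an isomorphism of
extensions $u:E\to E'$. The difference $u\tau-\tau'$ is a homomorphism
$\mathcal P(X)\to A$ which vanishes on the image of $\mathcal P(Y)$. It is zero by
Lemma \ref{paths}, so the two flat torsors are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}b)]
By Proposition \ref{modm} it suffices to show that $H_1^\ar(X,\Z)$ is finitely
generated. We use induction on $\dim X$. If $X'\to X$ is proper and an isomorphism
outside of a closed subscheme $Z$ with preimage $Z'$, then by \cite[\S3]{GS2} the
sequence
$$H_1^\ar(Z',\Z)\to H_1^\ar(X',\Z)\oplus H_1^\ar(Z,\Z)\to H_1^\ar(X,\Z)\to
H_0^\ar(Z',\Z)$$
is exact. So we can assume that $X$ is integral, and finite generation is invariant
under proper birational maps.

Let $Y\to X$ be an alteration with $Y$ smooth. By flattening \cite{RG} there is a
blow-up $X'\to X$ such that the strict transform $f:Y'\to X'$ of $Y$ is finite and
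flat, say of degree $n$. The group $H_1^\ar(Y,\Z)\cong\Pi(Y)$ is finitely generated by
part a), hence so is $H_1^\ar(Y',\Z)$. Since $f_*f^*=n$ on Suslin complexes,
$nH_1^\ar(X',\Z)$ is finitely generated. The quotient $H_1^\ar(X',\Z)/n$ is finite by
Proposition \ref{modm}. Thus $H_1^\ar(X',\Z)$ is finitely generated, and so is
$H_1^\ar(X,\Z)$.

The last statement of the theorem follows because a finitely generated abelian group
is a dense subgroup of its profinite completion.
\end{proof}

\end{document}
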